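# How much smoothness can a derivative oracle use? The exact complexity of finding stationary points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose the first $p$ derivatives of a nonconvex function are Lipschitz and an oracle returns the first $q$. For every $q\ge2$ and every $p$, we determine the dimension-free complexity of finding an $\epsilon$-stationary point. The result is tight up to constants, in all parameters, for deterministic and randomized algorithms. Second-order methods need $\Theta(\epsilon^{-4/3})$ queries for every $p\ge3$. Methods of order $q\ge3$ need $\Theta(\epsilon^{-(q+1)/q})$ queries for every $p\ge q$. We also remove the logarithm from the best first-order bound, which gives $\Theta(\epsilon^{-5/3})$ for $p\ge3$.

## 1. The problem and the results

Let $\mathcal F(\Delta;L_1,\dots,L_p)$ consist of all $f\in C^\infty(\mathbb R^d)$, in any dimension, such that
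$$f(0)-\inf f\le\Delta,\qquad \|D^{j+1}f(x)\|\le L_j\quad(x\in\mathbb R^d,\ 1\le j\le p).$$
Tensors carry the multilinear operator norm unless marked $F$ for Frobenius. For symmetric tensors the operator norm is attained on the diagonal (Banach's theorem).

An order-$q$ query returns $f(x),Df(x),\dots,D^qf(x)$. Let $Q_q^{\rm det}$ be the least integer $Q$ such that, in every dimension, some deterministic algorithm queries a point with $\|\nabla f\|\le\epsilon$ within $Q$ queries on every $f$ in the class. Define $Q_q^{\rm rand}$ likewise for measurable randomized algorithms with success probability $2/3$. The letters $c,C$ denote positive constants that depend only on $p$ and $q$.

### Previous results

* **$p\le q$.** The complexity is $\Theta(\epsilon^{-(p+1)/p})$. The upper bound is due to Nesterov and Polyak [6] and Birgin et al. [5]. The lower bound, due to Carmon, Duchi, Hinder and Sidford [2], holds for oracles of every order.
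* **$q=1<p$.** The upper bounds are $O(\epsilon^{-7/4})$ for $p=2$ [7] and $O(\epsilon^{-5/3}\log(1/\epsilon))$ for $p\ge3$ [4]. Improving on [3], Zhou [8] proved deterministic lower bounds $\Omega(\epsilon^{-7/4})$ and $\Omega(\epsilon^{-5/3})$. These were extended to randomized algorithms in [9, 10, 18]. The logarithm is listed as unresolved in [10].
* **$2\le q<p$.** He and Zhang [11] obtained $\tilde O(\epsilon^{-4/3})$ for $q=2$, $p=3$. Doikov and Grapiglia [12] attain the order-$p$ rate with $q=p-1$, at the price of a factor $d^{1/p}$; see also [20]. To my knowledge, no lower bound stronger than that of [2] was known in this range.

In convex optimization, an oracle of even order $q$ can exploit smoothness of order $q+1$ [13, 14]. We show that for nonconvex functions this happens at $q=2$ and at no higher order.

### New results

Let $(\bar L_j)$ be the largest log-convex sequence with $\bar L_j\le L_j$, and put $q^+=\max\{q,3\}$. Define
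$$\mathcal N=\Delta\min_{1\le j\le\min\{p,q^+\}}\bar L_j^{1/j}\epsilon^{-(j+1)/j},\qquad
\mathcal L=\begin{cases}\log\log\big(4+\bar L_2(\bar L_3^2\epsilon)^{-1/3}\big)&\text{if }q=2<p,\\0&\text{otherwise.}\end{cases}$$

**Theorem 1.** Let $q\ge2$ and $p\ge1$. Whenever $\mathcal N\ge C$,
$$c(\mathcal N+\mathcal L)\le Q_q^{\rm rand}\le Q_q^{\rm det}\le C(\mathcal N+\mathcal L).$$

The upper bound for $q=2$ comes from the next theorem.

**Theorem 2.** Let $f$ have gap at most $\Delta$, $\|D^3f\|\le L_2$ and $\|D^4f\|\le L_3$. A deterministic second-order method finds an $\epsilon$-stationary point in
$$O\Big(\Delta L_3^{1/3}\epsilon^{-4/3}+\log\log\big(4+L_2(L_3^2\epsilon)^{-1/3}\big)\Big)\ \text{ queries.}$$

**Theorem 3.** Let $f$ have gap at most $\Delta$, $\|D^2f\|\le L_1$ and $\|D^4f\|\le L_3$. If $\epsilon\le\min\{\Delta^{3/4}L_3^{1/4},L_1^{3/2}L_3^{-1/2}\}$, a deterministic first-order method finds an $\epsilon$-stationary point in $O(\Delta L_1^{1/2}L_3^{1/6}\epsilon^{-5/3})$ queries.

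For $\Delta=L_1=\dots=L_p=1$, these theorems close all the remaining cases, for both deterministic and randomized algorithms.

| Case | Previous lower bound | Previous upper bound | Complexity |
|---|---|---|---|
| $q=1,\ p\ge3$ | $\epsilon^{-5/3}$ | $\epsilon^{-5/3}\log(1/\epsilon)$ | $\Theta(\epsilon^{-5/3})$ |
| $q=2,\ p=3$ | $\epsilon^{-4/3}$ | $\tilde O(\epsilon^{-4/3})$ | $\Theta(\epsilon^{-4/3})$ |
| $q=2,\ p\ge4$ | $\epsilon^{-(p+1)/p}$ | $\tilde O(\epsilon^{-4/3})$ | $\Theta(\epsilon^{-4/3})$ |
| $3\le q<p$ | $\epsilon^{-(p+1)/p}$ | $\epsilon^{-(q+1)/q}$ | $\Theta(\epsilon^{-(q+1)/q})$ |

For fixed $\Delta$ and $L_j$, the bound $\Omega(\mathcal N)$ holds in dimension polynomial in $1/\epsilon$ for deterministic algorithms of every order $q\ge 2$, and for randomized second-order algorithms. Our other randomized bounds use a dimension given by a tower of exponentials.

### Ideas and credit

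The algorithms use the key idea of Wang, Zhang and Zhang [1], who treat minimax problems by a proximal version of "convex until proven guilty" [4]. One runs a fast convex method on $f+\alpha\|\cdot-x_0\|^2$, monitors it, and turns any failure into descent. He and Zhang [11] did this with Newton's method. Our Newton test becomes more lenient at each step, so a late failure gives a decrease large enough to pay for all the preceding steps. For Theorem 3 we monitor a method designed to make gradients small, in the style of [15, 16].

The lower bounds use zero-chains [2, 3] with auxiliary variables, as does [1]. All unknown information is placed in one homogeneous polynomial of degree above $q$. If that degree is odd, the polynomial is unbounded below, and we confine it by a public curved valley $y\approx\xi^2$.

Against randomized algorithms we add a fixed Gaussian mask, as in [17, 10]. For $q\ge3$ the information leaked per query does not vanish as the dimension grows, unlike in [10]. We show that it stays bounded, and that this suffices.

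## 2. Upper bounds

Replace $f$ by $f(rx)/(\epsilon r)$ with $r=(\epsilon/L_3)^{1/3}$. Then $\|D^4f\|\le1$, the target is $\|\nabla f\|\le1$, and the gap is at most $\Delta'=\Delta L_3^{1/3}\epsilon^{-4/3}$. At displacement $h$, the cubic Taylor model has errors at most $\|h\|^4/24$ in value, $\|h\|^3/6$ in gradient and $\|h\|^2/2$ in Hessian.

Both methods run in epochs, and $x_0$ denotes the start of the current epoch. To *restart* from a list of points means to query them and begin a new epoch at the one with the least value of $f$.

### 2.1 Proof of Theorem 2

Now $\|D^3f\|\le\Lambda:=L_2(L_3^2\epsilon)^{-1/3}$. Put
$$\Phi(x)=f(x)-f(x_0)+\tfrac32\|x-x_0\|^2,\qquad H_t=\nabla^2\Phi(x_t),\qquad \|v\|_t^2=v^\top H_tv,$$
$$h_t=-H_t^{-1}\nabla\Phi(x_t),\qquad \nu_t=\|h_t\|_t,\qquad u_t=h_t/\nu_t,\qquad \beta_t=100\cdot2^t.$$
The method stops as soon as a query has $\|\nabla f\|\le1$. An epoch runs as follows.

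1. If $\nabla^2f(x_0)$ has a unit eigenvector $v$ with eigenvalue at most $-1$, restart from $x_0\pm v$.
2. Otherwise $H_0\succeq2I$. If $\nu_0>1/400$, restart from $x_0+\lambda u_0$ and $x_0-2\lambda u_0$, where $\lambda=1/800$.
3. Otherwise, for $t=0,1,\dots$, query $x_{t+1}=x_t+h_t$. The test at step $t$ *fails* if some $w$ with $\|w\|_t=1$ satisfies $|w^\top(H_{t+1}-H_t)w|>\beta_t\nu_t$. In that case restart from the six points
$$x_t\pm v,\qquad v\in\{u_t,\ (u_t+w)/2,\ (u_t-w)/2\}.$$

In case 1, the mean of the two values is at most $f(x_0)-\frac12+\frac1{24}$. In case 2, the cubic terms cancel in
$$8\Phi(x_0+\lambda u_0)+\Phi(x_0-2\lambda u_0)\le-6\nu_0\lambda+6\lambda^2+\lambda^4\le-5\lambda^2.$$
So both cases decrease $f$ by an absolute constant, using three queries.

In case 3, put $z_t=2\beta_t\nu_t$. We claim that if all tests before step $t$ pass, then
$$z_t\le2^{-2^t},\qquad H_t\succeq2\prod_{i<t}(1-z_i/2)\,I\succeq I,\qquad \Phi(x_t)\le0.\tag{1}$$
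This holds for $t=0$, and the bound on the product follows from $\sum_i2^{-2^i}<1$. It implies $\|x_t-x_0\|\le\sum_{i<t}\nu_i\le1/200$. In particular, if $\nu_t=0$ then the method has already stopped.

Assume (1) and write $\mathcal T=D^3f(x_t)$. Since $\|\cdot\|\le\|\cdot\|_t$, for $\|w\|_t=1$ we have
$$\big|w^\top(H_{t+1}-H_t)w-\nu_t\mathcal T[u_t,w,w]\big|\le\nu_t^2/2\le\nu_t.\tag{2}$$

*Suppose the test passes.* Then $H_{t+1}\succeq(1-z_t/2)H_t\succeq\frac34H_t$. By (2), the bilinear form $\mathcal T[u_t]$ has norm at most $\beta_t+1$ with respect to $\|\cdot\|_t$. Expanding $\nabla\Phi(x_{t+1})$ about $x_t$ gives
$$\nu_{t+1}\le\sqrt{4/3}\,\big((\beta_t+1)\nu_t^2/2+\nu_t^3/6\big)\le\beta_t\nu_t^2 .$$
Hence $z_{t+1}\le z_t^2$. Also
$$\Phi(x_{t+1})-\Phi(x_t)\le-\nu_t^2/2+(\beta_t+1)\nu_t^3/6+\nu_t^4/24\le0 .$$
This proves (1) for $t+1$.

*Suppose the test fails.* By (2), $|\mathcal T[u_t,w,w]|\ge\beta_t-1$. The identity
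$$6\mathcal T[u,w,w]=8\mathcal T[\tfrac{u+w}2]^3+8\mathcal T[\tfrac{u-w}2]^3-2\mathcal T[u]^3$$
shows that one of the three vectors $v$ has $|\mathcal T[v]^3|\ge(\beta_t-1)/3$. As $\|v\|_t\le1$,
$$\min_\pm\Phi(x_t\pm v)\le\nu_t+\tfrac12+\tfrac1{24}-\tfrac{\beta_t-1}{18}\le-2^t.$$
The epoch has used at most $t+8$ queries and decreased $f$ by at least $2^t$.

Thus the completed epochs use $O(\Delta')$ queries in total. In the last epoch,
$$\|\nabla f(x_{t+1})\|\le\Lambda\nu_t^2/2+3/200,$$
which is at most $1$ once $2^{2^t}\ge\Lambda$. That epoch uses $O(\log\log(4+\Lambda))$ queries. ∎

### 2.2 Proof of Theorem 3

Put $L=1+L_1(L_3\epsilon^2)^{-1/3}$, $n=\lceil\sqrt L\rceil$ and $\delta=10^{-3}$. The function
$$\Phi(x)=f(x)-f(x_0)+\tfrac12\|x-x_0\|^2$$
has an $L$-Lipschitz gradient. Set $m_{n-1}=2$, $\beta_n=0$, and
$$m_{t-1}=\sqrt{m_t^2+m_t+1},\qquad\beta_t=\frac{m_t}{1+m_{t-1}}\in(0,1)\qquad(0\le t<n).$$
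With $x_{-1}=x_0$ and $v_t=x_t-x_{t-1}$, compute and query
$$y_t=x_t+\beta_tv_t,\qquad x_{t+1}=y_t-\nabla\Phi(y_t)/L\qquad(0\le t\le n).$$
Monitor the convexity inequality
$$\Phi(z)\ge\Phi(y_t)+\langle\nabla\Phi(y_t),z-y_t\rangle.\tag{3}$$
Test it for $z=x_t$ at step $t$. At the end, test it for $z=x_{n+1}$ and every $t<n$. Restart at once from any queried point with $f\le f(x_0)-\delta$.

We show that, within $O(n)$ queries, the epoch finds either such a point or a point with $\|\nabla f\|\le1$. The total is then $O(n(1+\Delta'))$, as claimed. Assume that none of the queried $x_t,y_t$ causes a restart.

Smoothness and (3) give
$$\tfrac2L\big(\Phi(x_{t+1})-\Phi(z)\big)\le\|y_t-z\|^2-\|x_{t+1}-z\|^2.\tag{4}$$
Taking $z=x_t$ shows that $\Phi(x_t)+\frac L2\|v_t\|^2$ does not increase while the tests pass. Hence, up to the first failure,
$$-\delta\le\Phi(x_t)\le0,\qquad\|x_t-x_0\|^2+L\|v_t\|^2\le2\delta .$$
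Smoothness along the line through $x_{t-1}$ and $x_t$ then gives
$$\Phi(y_t)\le(1+\beta_t)\Phi(x_t)-\beta_t\Phi(x_{t-1})+L\|v_t\|^2\le3\delta .$$

*Suppose a test fails.* Write $z=y_t+\ell u$ with $\|u\|=1$ and $0<\ell\le3\sqrt{2\delta}<1$. Put
$$\psi(s)=\Phi(y_t+su),\qquad \phi(s)=f(y_t+su)-f(x_0).$$
Let $w$ minimize $\psi''$ on $[0,\ell]$. Since (3) fails, $\psi''(w)=-\mu<0$. Comparison with the chord gives $\phi(w)\le\psi(w)\le3\delta+\mu/8$. As $\phi''(w)=-\mu-1$,
$$\tfrac12\big(\phi(w+1)+\phi(w-1)\big)\le3\delta-\tfrac12+\tfrac1{24}.$$
Query $\phi$ at $\pm1$ and $\pm2$. The interpolating cubic is within $1/6$ of $\phi$ on $[-2,2]$. Query its minimizer on that interval. There
$$\phi\le3\delta-\tfrac{11}{24}+\tfrac13\le-\delta,$$
so the method restarts.

*Suppose all tests pass.* Put $d_t=x_t-x_{n+1}$ and $E_t=\frac2L(\Phi(x_t)-\Phi(x_{n+1}))$. Define weights by $a_0=1$, $b_t=a_t/m_t$ and $a_{t+1}=a_t+b_t$ for $-1\le t<n$. The definitions give
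$$b_t\beta_t=b_{t-1},\qquad a_{t+1}\beta_t^2=a_{t-1}-b_{t-1}\qquad(0\le t<n).$$
Add $a_t$ times (4) with $z=x_t$ to $b_t$ times (4) with $z=x_{n+1}$, and use $d_t=d_{t+1}-v_{t+1}$. The result is $U_{t+1}\le U_t$ for $0\le t<n$, where
$$U_t=a_tE_t+(a_{t-1}-b_{t-1})\|v_t\|^2+2b_{t-1}\langle d_t,v_t\rangle .$$

We have $U_0=E_0\le2\delta/L$. The last step is a plain gradient step, so $d_n=\nabla\Phi(x_n)/L$ and $E_n\ge\|d_n\|^2$. Since $m_{n-1}=2$,
$$U_n\ge\tfrac{a_n}3\big(3\|d_n\|^2+\|v_n\|^2+2\langle d_n,v_n\rangle\big)\ge\tfrac23a_n\|d_n\|^2.$$
Therefore $\|\nabla\Phi(x_n)\|^2\le3L\delta/a_n$.

Finally, $m_{t-1}\ge m_t+\frac12$, so $m_{-1}\ge n/2$ and $\sum_tm_t^{-2}\le4/3$. Also $m_{t-1}^2/m_t^2\le(1+m_t^{-1})(1+m_t^{-2})$. Hence
$$a_n=\prod_{t=0}^{n-1}(1+m_t^{-1})\ge\tfrac14m_{-1}^2e^{-4/3}\ge n^2/64 .$$
It follows that $\|\nabla f(x_n)\|\le\sqrt{192\delta}+\sqrt{2\delta}<1$. ∎

## 3. Hiding a polynomial chain

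From now on $q\ge2$. Fix a smooth odd function $\sigma$ with $0\le\sigma'\le1$, $\sigma(t)=t$ on $[-1,1]$, and $\sigma'=0$ outside $[-2,2]$. Put $\sigma_\rho(t)=\rho\sigma(t/\rho)$, so that $|\sigma_\rho(t)|\le\min\{|t|,2\rho\}$.

Let $q\le k\le q^+$, $\rho\ge2$ and $N\ge2$. A *chain* is a function on $\mathbb R^{2N}$ of the form
$$G=\sum_{i=1}^N\Big[V_i(\xi_i,y_i)-b_is_i^{k+1}-c_is_{i-1}^ks_i\Big],\qquad s_i=\sigma_\rho(\xi_i),\quad s_0=1,\tag{5}$$
with smooth $V_i$. We set $s_{N+1}=0$.

**Proposition 4.** Suppose the following hold, where $K\ge1$ and $\gamma\in(0,1]$ depend only on $p,q$, and $\theta\in(0,1]$.

* (a) $V_i\ge0=V_i(0)$, $\ |\xi|\le K\rho\|\nabla V_i(\xi,y)\|$, and $\|D^{j+1}V_i\|\le K\rho^{q^+-j}$ for $1\le j\le p$.
* (b) $|b_i|,|c_i|\le K\rho^{q^+-k}$.
* (c) $G\ge-\Gamma$.
* (d) $\|\nabla G\|\le\gamma$ implies $|s_N|\ge\theta$.

Then there is a dimension in which, for every randomized order-$q$ algorithm, some smooth $F$ satisfies
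$$F(0)-\inf F\le\Gamma+1,\qquad\|D^{j+1}F\|\le C\rho^{q^+-j}\quad(1\le j\le p),\tag{6}$$
and with probability at least $3/4$ the first $N-1$ queries all have $\|\nabla F\|>\gamma/2$. If the algorithm is deterministic or $k>q$, the dimension can be taken polynomial in $N$, $\rho$ and $1/\theta$.

**Proof.**

*Step 1: a family of functions.* We make $n$ copies of each link, only one of which is active. Let $\mathcal X=\mathbb R^{N\times n}$. Given $a\in\{1,\dots,n\}^N$ with $a_1=1$, let $e_i\in\mathcal X$ be the basis vector at position $(i,a_i)$. Put
$$S_a=\sum_{i=1}^Nb_i\,e_i^{\otimes(k+1)}+\sum_{i=2}^Nc_i\,e_{i-1}^{\otimes k}\otimes e_i .$$

Let $R=C_1N\rho^{p+q^++2}$ with $C_1$ a large constant, and let $\eta=R^{-k-2}$. Take a smooth $\chi_0:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$. Put
$$\chi(x)=\chi_0(\|x\|^2/R^2),\qquad\Psi(x)=\chi(x)\sigma_\rho(x),$$
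where $\sigma_\rho$ acts entrywise. For any $T\in\mathcal X^{\otimes(k+1)}$, define on $\mathcal X\times\mathcal X$
$$F_T(x,y)=\sum_{i,l}V_i(x_{il},y_{il})-c_1\chi(x)^{k+1}\sigma_\rho(x_{11})-\langle T,\Psi(x)^{\otimes(k+1)}\rangle .$$

Suppose $\|T-S_a\|\le\eta$. Write $F_T=U-\chi^{k+1}H-E$, where $U$ is the first sum, $s_i=\sigma_\rho(x_{ia_i})$, and
$$H=\sum_i(b_is_i^{k+1}+c_is_{i-1}^ks_i),\qquad E=\langle T-S_a,\Psi^{\otimes(k+1)}\rangle .$$

The following estimates do not depend on $n$. Each summand of $U$ and $H$ has $(j+1)$st derivative at most $C\rho^{q^+-j}$ for $1\le j\le p$. Each variable occurs in at most three summands, and $j+1\ge2$. Hence the same bound, with a larger $C$, holds for $U$ and $H$.

We have $\|\Psi\|\le2R$, and $\|D^j\Psi\|\le C$ for $1\le j\le p+1$. For $0\le j\le p+1$ we also have
$$\|D^jH\|\le CN\rho^{q^++1},\qquad\|D^j\chi\|\le CR^{-j},\qquad\|D^jE\|\le C/R\le\min\{\rho^{-p},\gamma/2\}.$$
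The Leibniz rule and the choice of $R$ now give the derivative bounds in (6).

Next, $F_T(0)=0$. At each point, $U-\chi^{k+1}H$ is a convex combination of $U\ge0$ and $U-H\ge-\Gamma$. This gives the gap bound in (6).

If $\|x\|\ge R$, then (a) gives
$$\|\nabla F_T\|\ge R/(K\rho)-CN\rho^{q^++1}>1.$$
If $\|x\|<R$, then $\chi=1$ near $x$, and the active coordinates of $\nabla(F_T+E)$ form $\nabla G$. By (d),
$$\|\nabla F_T(x,y)\|\le\gamma/2\quad\Longrightarrow\quad|\langle\Psi(x),e_N\rangle|\ge\theta .$$

Let $\mathcal V_t$ be the span of the vectors $\Psi(x)$ over the first $t$ queries, and let $\pi_t$ be the orthogonal projection onto it. It suffices to arrange that
$$\|T-S_a\|\le\eta\qquad\text{and}\qquad\|\pi_{N-1}e_N\|<\theta/(2R).\tag{7}$$

*Step 2: what the oracle reveals.* Put $g=k+1-q\in\{1,2\}$. The tensor space is the orthogonal sum of $2^{k+1}$ products of $\mathcal V_t$ and $\mathcal V_t^\perp$. Let $\Pi_t$ project onto the sum of the products with at least $g$ factors $\mathcal V_t$. Its range is spanned by the simple tensors with at least $g$ factors in $\mathcal V_t$, so it increases with $t$.

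The other products have at least $q+1$ factors $\mathcal V_t^\perp$. Hence, for $w\in\mathcal V_t$,
$$(I-\Pi_t)(w+h)^{\otimes(k+1)}=O(\|h\|^{q+1}).$$
So the first $t$ answers depend on $T$ only through $\Pi_tT$.

Moreover, if $v_0,\dots,v_k$ are unit vectors with $\|\pi_tv_l\|^2\le\omega$, then
$$\|\Pi_t(v_0\otimes\dots\otimes v_k)\|_F^2\le2^{k+1}\omega^g.\tag{8}$$

*Step 3: deterministic algorithms.* Put $u_1=e_1$. When query $t\le N-1$ is announced, choose $a_{t+1}$ with $\|\pi_te_{t+1}\|^2\le N/n$. This is possible because $\operatorname{tr}\pi_t\le N$. Put $u_{t+1}=e_{t+1}-\pi_te_{t+1}$.

Let $T$ be $S_a$ with each $e_i$ replaced by $u_i$. In its terms of index $i\ge t+2$, every factor is orthogonal to $\mathcal V_t$. So $\Pi_tT$ depends only on $u_1,\dots,u_{t+1}$, and each query can be answered consistently with the later choices.

Finally, $\|T-S_a\|\le CN\rho\sqrt{N/n}$ and $\|\pi_{N-1}e_N\|\le\sqrt{N/n}$. Thus (7) holds for polynomially large $n$.

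*Step 4: randomized algorithms.* Draw $a_2,\dots,a_N$ independently and uniformly. Let $T=S_a+\varsigma Z$, where $Z$ is independent of $a$ and has independent standard Gaussian entries.

A union bound over a $1/(2k+2)$-net of the sphere in each factor gives $\|Z\|\le C\sqrt{Nn}$ with probability at least $7/8$. Take $\varsigma=\eta/(C\sqrt{Nn})$. The first condition in (7) then holds with that probability.

Fix the algorithm's random seed, and reveal $\Pi_tT$ after query $t$. For numbers $M_t$ chosen below, let $\mathcal B_t$ be the event that $\|\pi_te_i\|^2>M_t/n$ for some $i>t$. We take $M_0=0$ and $\pi_0=0$, so $\mathcal B_0$ is empty.

Fix $0\le t\le N-2$. Write $S_a=S'+S''$, where $S''$ collects the terms of index $i\ge t+2$. Let $\mathbb P_0$ be the law under which $T=S'+\varsigma Z$ instead. Under $\mathbb P_0$, the space $\mathcal V_{t+1}$ is independent of $a_{t+2},\dots,a_N$. Thus $\mathbb E_0\|\pi_{t+1}e_i\|^2\le N/n$ for $i\ge t+2$, and Markov's inequality gives
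$$\mathbb P_0(\mathcal B_{t+1})\le N^2/M_{t+1}.$$

The projections $\Pi_l-\Pi_{l-1}$ are mutually orthogonal, and each is determined by the earlier observations. Given $a$ and the past, $(\Pi_l-\Pi_{l-1})Z$ is therefore a standard Gaussian on the range of that projection. Multiplying the conditional densities, we find the likelihood ratio of $\mathbb P$ to $\mathbb P_0$ for $a$ and the first $t$ observations:
$$Y(S'')=\exp\Big(\varsigma^{-2}\big[\langle\Pi_tS'',T-S'\rangle-\tfrac12\|\Pi_tS''\|_F^2\big]\Big).$$
These data determine $\mathcal B_t$ and $\mathcal B_{t+1}$. The variable $Y(2S'')$ is also a likelihood ratio, so $\mathbb E_0Y(2S'')=1$. Furthermore,
$$Y(S'')^2=Y(2S'')\exp\big(\varsigma^{-2}\|\Pi_tS''\|_F^2\big).$$

The tensor $S''$ involves only $e_{t+1},\dots,e_N$. So outside $\mathcal B_t$, (8) gives
$$\varsigma^{-2}\|\Pi_tS''\|_F^2\le JM_t^gn^{1-g},\qquad J=CN^3\rho^2\eta^{-2}.$$
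Here $J$ does not depend on $n$. By Cauchy–Schwarz,
$$\mathbb P(\mathcal B_{t+1}\setminus\mathcal B_t)^2\le\exp(JM_t^gn^{1-g})\,N^2/M_{t+1}.$$

If $g=1$, set $M_{t+1}=64N^4e^{JM_t}$. If $g=2$, set $M_t=200N^4$ for all $t\ge1$ and require $n\ge JM_1^2$. In both cases the $M_t$ do not depend on $n$, and $\mathbb P(\mathcal B_{t+1}\setminus\mathcal B_t)\le1/(8N)$. Summing gives $\mathbb P(\mathcal B_{N-1})\le1/8$.

Require also $n>4R^2M_{N-1}/\theta^2$. Then (7) holds with probability at least $3/4$, for every seed. By Fubini's theorem, some fixed $(a,Z)$ satisfies (7) with probability at least $3/4$ over the seed. ∎

## 4. Two chains

### 4.1 The main chain

**Lemma 5.** Let $k=q^+$. For every $\rho\ge2$ and $N\ge2$ there is a chain satisfying (a)–(d), with $\Gamma\le CN$ and with $\theta$ depending only on $k$.

**Proof.** Let $\alpha$ be the even member of $\{k-1,k\}$ and $\beta$ the odd one. Define the nonnegative convex functions
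$$P(t)=\rho^{k-3}\int_0^t\sigma_{\rho^2}(w)\,dw,\qquad W(t)=\int_0^t\sigma_\rho(w)^\beta\,dw .$$
Put $A=2^k(k+2)$ and $\theta=1/(4A)$. Choose $\kappa\in(0,1]$, depending only on $k$, such that
$$2k\kappa|s|^{k-1}\le\tfrac12s^\alpha+\tfrac12\kappa\theta^k\qquad(|s|\le2).\tag{9}$$
This is possible: (9) holds for every $\kappa$ where $4k|s|^{k-1}\le\theta^k$, and elsewhere $s^\alpha$ is bounded away from zero. Put $\gamma=\kappa\theta^k/16$ and $\tau=2\gamma$. The chain is
$$G=\sum_{i=1}^N\Big[\frac\tau2\xi_i^2-\frac{s_i^{\alpha+1}}{\alpha+1}+A\big(P(s_i^2-y_i)+W(y_i)\big)-\kappa s_{i-1}^ks_i\Big].$$

*The valley.* Write $s=\sigma_\rho(\xi)$, $\lambda=P'(s^2-y)$ and $\mu=W'(y)$. One of $s^2-y$ and $y$ is at least $s^2/2$. Also $\mu\le s^{2\beta}$ if $y\le s^2$, and $\lambda\le0$ otherwise. Therefore
$$\max\{\lambda,\mu\}\ge0,\qquad\min\{\lambda,\mu\}\le s^{2\beta}.\tag{10}$$

Suppose $|s|\ge2$, and put $\omega=|s|/2\in[1,\rho]$. Since $k\ge3$,
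$$P'(\omega^2)=\rho^{k-3}\omega^2\ge\omega^{k-1},\qquad W'(\omega^2)\ge W'(\omega)\ge\omega^{k-1}.$$
One of $s^2-y$ and $y$ is at least $2\omega^2$, so
$$\max\{\lambda,\mu\}\ge(|s|/2)^{k-1},\qquad P(s^2-y)+W(y)\ge(|s|/2)^{k+1}\qquad(|s|\ge2).\tag{11}$$

*Properties (a) and (b).* Put $B=1$ if $k$ is even and $B=2/\tau$ if $k$ is odd. Then $G$ has the form (5) with $b_i=B/(k+1)$, $c_i=\kappa$ and
$$V_i=V=v(\xi)+A\big(P(s^2-y)+W(y)\big),\qquad v(\xi)=\frac\tau2\xi^2-\frac{s^{\alpha+1}}{\alpha+1}+\frac{Bs^{k+1}}{k+1}.$$
This gives (b).

For even $k$, $v=\tau\xi^2/2$. For odd $k$,
$$v'=\tau\xi+\sigma_\rho'(\xi)s^{k-1}(Bs-1).$$
The second term opposes the sign of $\xi$ only if $0<s<1/B$, and then its size is at most $s/B\le\tau\xi/2$. In both cases $\xi v'(\xi)\ge\tau\xi^2/2$. Hence $V\ge0=V(0)$.

We have $\partial_yV=A(\mu-\lambda)$, so (10) gives $A\lambda\ge-|\partial_yV|$. Since $\partial_\xi V=v'+2A\lambda s\sigma_\rho'(\xi)$,
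$$\tau|\xi|/2\le|\partial_\xi V|+4\rho|\partial_yV|.$$
This is the gradient condition in (a).

For the derivative bounds, write
$$P(s^2-y)=\rho^{k+1}P_1\big(\sigma(\xi/\rho)^2-y/\rho^2\big),\qquad W(y)=\rho^{\beta+1}W_1(y/\rho),$$
where $P_1'=\sigma$ and $W_1'=\sigma^\beta$. The derivatives of positive order of $P_1$ and $W_1$ are bounded. The inner functions have $j$th derivatives $O(\rho^{-j})$ for $j\ge1$. The powers $s^l=\rho^l\sigma(\xi/\rho)^l$, $l\le k+1$, scale in the same way. Thus $\|D^{j+1}V\|\le C\rho^{k-j}$.

*Property (c).* Young's inequality gives
$$\sum_i|s_{i-1}|^k|s_i|\le1+\sum_i|s_i|^{k+1}.$$
By (11), the quantity $A(P+W)-|s|^{\alpha+1}-|s|^{k+1}$ is nonnegative when $|s|\ge2$. Otherwise it is at least $-2^{k+2}$. So $G\ge-2^{k+2}N-1$.

*Property (d).* Suppose $\|\nabla G\|\le\gamma$. Then $A|\lambda_i-\mu_i|\le\gamma$ for every $i$, and
$$\partial_{\xi_i}G=\tau\xi_i+\sigma_\rho'(\xi_i)\Big[2A\lambda_is_i-s_i^\alpha-\kappa s_{i-1}^k-k\kappa s_i^{k-1}s_{i+1}\Big].\tag{12}$$

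Let $i$ maximize $|s_i|$, and suppose $|s_i|\ge2$. The last three terms in the bracket have total size at most $(k+2)|s_i|^k$. By (11),
$$A\lambda_i\ge2(k+2)|s_i|^{k-1}-1\ge(k+2)|s_i|^{k-1}.$$
So the bracket has the sign of $\xi_i$, and $|\partial_{\xi_i}G|\ge2\tau>\gamma$. This is a contradiction. Hence $|s_i|<2\le\rho$ for all $i$, which gives $\xi_i=s_i$ and $\sigma_\rho'(\xi_i)=1$.

We now show by induction that $s_i\ge\theta$, starting from $s_0=1$. Suppose $s_{i-1}\ge\theta>s_i$. By (10),
$$-\gamma\le A\lambda_i\le As_i^{2\beta}+\gamma .$$
Use the left inequality if $s_i\le0$. Use the right one, with $2\beta\ge\alpha$ and $2A\theta=\frac12$, if $0<s_i<\theta$. Both cases give
$$2A\lambda_is_i\le\tfrac12s_i^\alpha+4\gamma .$$
Then (12) and (9) yield
$$\partial_{\xi_i}G\le\tau+4\gamma-\tfrac12s_i^\alpha-\kappa\theta^k+2k\kappa|s_i|^{k-1}\le\tau+4\gamma-\tfrac12\kappa\theta^k=-2\gamma .$$
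This contradicts $\|\nabla G\|\le\gamma$. Hence $s_N\ge\theta$. ∎

### 4.2 A chain with bounded gap

**Lemma 6.** Let $k=q=2$, $A_i=4^{5^{i-1}}$ and $\rho\ge A_N$. Take $V_i=\frac12A_i^2\xi^2+\frac12\sigma_\rho(\xi)^4$, $b_i=0$ and $c_i=A_i$. This chain satisfies (a)–(d) with $\Gamma=\frac12$, $\gamma=1$ and $\theta=A_N^{-2}$.

**Proof.** Properties (a) and (b) follow from $1\le A_i\le\rho$ and $q^+=3$. Put $r_i=A_is_i-s_{i-1}^2$ for $1\le i\le N+1$, so that $r_{N+1}=-s_N^2$. Since $|\xi_i|\ge|s_i|$, we have $G+\frac12\ge\frac12\sum_ir_i^2$. This proves (c).

Suppose $\|\nabla G\|\le1$ and $|s_N|<A_N^{-2}$. We show by downward induction that $|s_i|\le A_i^{-2}$ and $|r_{i+1}|\le1$. This holds for $i=N$. If it holds for $i$, then $\xi_i=s_i$ and $\partial_{\xi_i}G=A_ir_i-2s_ir_{i+1}$. Hence
$$|r_i|\le2/A_i\le1,\qquad s_{i-1}^2\le A_i|s_i|+|r_i|\le3/A_i .$$
For $i\ge2$ we have $3/A_i\le A_{i-1}^{-4}$, so the induction continues. For $i=1$ we get $1=s_0^2\le3/4$, a contradiction. ∎

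## 5. Proof of Theorem 1

**Reduction to log-convex constants.** The Landau–Kolmogorov inequality [19] states that, for smooth $\phi:\mathbb R\to\mathbb R$ and integers $0<a<b$,
$$\|\phi^{(a)}\|_\infty\le2\|\phi\|_\infty^{1-a/b}\|\phi^{(b)}\|_\infty^{a/b}.$$
Applying it to the functions $t\mapsto D^{i+1}f(x+tv)[v]^{i+1}$ gives
$$\mathcal F(\Delta;\bar L)\subseteq\mathcal F(\Delta;L)\subseteq\mathcal F(\Delta;2\bar L).$$
Doubling $\bar L$ changes $\mathcal N+\mathcal L$ by at most a constant factor. So we may assume $L=\bar L$.

**Upper bound.** Let $j$ attain the minimum in $\mathcal N$. If $j>q$, then $q=2$ and $j=3$, and Theorem 2 applies.

Otherwise use the regularized Taylor method [5]. Let $h$ minimize the degree-$j$ Taylor polynomial at $x$ plus $2L_j\|h\|^{j+1}/(j+1)!$. Taylor's theorem gives
$$f(x+h)\le f(x)-\frac{L_j\|h\|^{j+1}}{(j+1)!},\qquad\|\nabla f(x+h)\|\le\frac{3L_j\|h\|^j}{j!}.$$
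So each step either reaches an $\epsilon$-stationary point or decreases $f$ by $c\Delta/\mathcal N$.

**Scaling for the lower bounds.** Given $r_0>0$, put $\ell_j=L_jr_0^j/\epsilon$. This sequence is log-convex. Suppose $\rho\ge2$ satisfies
$$\rho^{q^+-j}\le2^{q^+}\ell_j\qquad(1\le j\le p).\tag{13}$$
For $F$ as in Proposition 4, put
$$f(x)=\frac{2\epsilon r}\gamma F(x/r),\qquad r=C_2r_0,$$
with $C_2$ a large constant. By (6) and (13), $\|D^{j+1}f\|\le L_j$ for $1\le j\le p$. The gap of $f$ is at most $C\epsilon r_0(\Gamma+1)$. Also $\|\nabla f(x)\|>\epsilon$ whenever $\|\nabla F(x/r)\|>\gamma/2$. Therefore
$$C\epsilon r_0(\Gamma+1)\le\Delta\quad\Longrightarrow\quad Q_q^{\rm rand}\ge N.\tag{14}$$

**The term $\mathcal N$.** Let $k=q^+$ and $r_0=\max_{j\le\min\{p,k\}}(\epsilon/L_j)^{1/j}$. Then $\mathcal N=\Delta/(\epsilon r_0)$, and $\ell_j\ge1$ for $j\le\min\{p,k\}$.

Let $\rho_0$ be the largest of $1$ and the numbers $\ell_j^{-1/(j-k)}$ for $k<j\le p$. We claim that $\rho_0^{k-i}\le\ell_i$ for all $i\le p$. This is immediate if $i\ge k$ or $\rho_0=1$. Otherwise $\ell_j=\rho_0^{k-j}$ for some $j>k>i$, and log-convexity gives
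$$1\le\ell_k^{\,j-i}\le\ell_i^{\,j-k}\ell_j^{\,k-i}=(\ell_i\rho_0^{\,i-k})^{j-k}.$$
This proves the claim, so $\rho=2\rho_0$ satisfies (13). Lemma 5 and (14), with $N=\lfloor c\mathcal N\rfloor$, give $Q_q^{\rm rand}\ge\lfloor c\mathcal N\rfloor$.

**The term $\mathcal L$.** Let $q=2<p$ and $r_0=(\epsilon/L_3)^{1/3}$. Then $\ell_3=1$ and $\ell_2=\Lambda=L_2(L_3^2\epsilon)^{-1/3}$. If $\Lambda<4^5$, then $\mathcal L$ is bounded and is absorbed by $\mathcal N$.

Otherwise take $\rho=\Lambda$. Log-convexity gives $\ell_j\ge\Lambda^{3-j}$ for all $j$, so (13) holds. Apply Lemma 6 with $N=1+\lfloor\log_5\log_4\Lambda\rfloor$. Since $\Gamma=\frac12$ and $\Delta/(\epsilon r_0)\ge\mathcal N\ge C$, (14) gives $Q_2^{\rm rand}\ge N\ge c\mathcal L$.

The larger of the two lower bounds is at least half their sum. ∎
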